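\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\eps}{\varepsilon}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\San}{\mathsf{San}}
\newcommand{\Eval}{\mathsf{Eval}}
\newcommand{\Enc}{\mathsf{Enc}}
\newcommand{\Dec}{\mathsf{Dec}}
\newcommand{\plain}{\mathsf{plain}}
\newcommand{\probe}{\mathsf{probe}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Hardness of Private Query Release over Small Universes\\ from One-Way Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider differentially private (DP) release of counting queries over a data universe of polynomial size. Given $n$ records, the algorithm must publish a summary, in any format, from which each query of a large workload can be answered efficiently. Hardness for such universes was known only under indistinguishability obfuscation, and with universe size $\tilde O(n^7)$.

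We prove hardness from one-way functions alone, with a universe of size $O(n^2)$. This size is optimal up to a constant factor. The result holds for every constant $\eps$, for $\delta=\Theta(1/n)$, and for error $\alpha n$ with any constant $\alpha<1/2$. Assuming exponentially secure pseudorandom generators, we also determine, up to a factor of $O(\sqrt{\log N})$, the worst-case maximum error of efficient algorithms for $2^L$ queries over a universe of size $N$: it is $\min\{n,\sqrt{NL}/\eps\}$.
\end{abstract}

\section{Introduction}

Differential privacy (DP)~\cite{DMNS06,DKMMN06} allows statistics about a population to be published while limiting what they reveal about any one person. It asks that replacing one record change the distribution of the output only slightly, as measured by parameters $\eps$ and $\delta$ (Definition~\ref{def:dp}).

One of the basic tasks in this area is \emph{query release}. A curator holds $n$ records from a universe $\cX$ of size $N$. There is a fixed workload $\cQ$ of counting queries, each asking how many records satisfy some predicate. The curator publishes a single summary, and analysts later compute from it approximate answers to the queries that interest them.

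Without limits on computation, very large workloads can be handled~\cite{BLR08}. Private multiplicative weights~\cite{HR10,GRU12} achieves error about $\sqrt{n\log|\cQ|}$, and comparable bounds were recently obtained under pure DP~\cite{Fit26,Zou26}. These algorithms take time at least $|\cQ|$. A much simpler algorithm adds noise to the histogram of the dataset. It never looks at the workload, but its error is about $\sqrt N/\eps$ per query, so it is useful only when $N\lesssim\eps^2n^2$. When the universe is of polynomial size and the workload is exponentially large, one would like an algorithm that runs in time $\poly(n,N,\log|\cQ|)$ and still has small error.

Kowalczyk, Malkin, Ullman, and Zhandry~\cite{KMUZ16} ruled this out for $N=\tilde O(n^7)$, assuming indistinguishability obfuscation (iO) and one-way functions. Kowalczyk, Malkin, Ullman, and Wichs~\cite{KMUW18} later proved hardness of query release from one-way functions alone, answering a question of Vadhan~\cite{Vad17}, but their universe has superpolynomial size. For small universes, both the necessary assumption and the right exponent remained open:
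\begin{quote}\centering\slshape
Do one-way functions make private query release hard over a universe of\\ polynomial size? If so, how large must the universe be?
\end{quote}

\subsection{Our Contributions}

We settle both questions. Our lower bounds place no restriction on the format of the summary.

\begin{itemize}
\item \textbf{Hardness from one-way functions.} Assume that one-way functions exist. For all constants $\eps,\gamma>0$ and $\alpha<1/2$, we give a workload over a universe of size $O(n^2)$, with queries described by $n^\gamma$ bits and computable in time $n^\gamma$, that no polynomial-time $(\eps,c/n)$-DP algorithm releases with error $\alpha n$ (Theorem~\ref{thm:owf}). Here $c>0$ is a small constant. The bound holds even if each answer only has to be accurate with probability $0.51$.

\item \textbf{Hardness for maximum error.} Assume exponentially secure pseudorandom generators, and let $\log^2N\ll L\le N$. For some workload of at most $2^L$ queries, every DP algorithm running in time $2^{o(L/\log N)}$ has maximum error $\Omega(\min\{n,\sqrt{NL/\log N}/\eps\})$ (Theorem~\ref{thm:max}).
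\end{itemize}

The first result is tight up to constant factors in both $N$ and $\delta$. If the universe is smaller by a suitable constant factor, the noisy histogram succeeds. If $\delta$ is larger by a suitable constant factor, one can publish a constant number of random records. The second result matches the better of the noisy histogram and the trivial error $n$, up to a factor of $O(\sqrt{\log N})$.

The difficulty is purely computational, since an inefficient algorithm releases the workload of Theorem~\ref{thm:owf} with error $n^{(1+\gamma)/2+o(1)}$. It is also specific to publishing a summary. A curator who stays online can answer any polynomial number of these queries in polynomial time with error $\tilde O(\sqrt n)$~\cite{HR10}. Thus one-way functions already separate interactive from non-interactive privacy over a universe of quadratic size.

\subsection{Technical Overview}

As in~\cite{KMUW18}, our records are ciphertexts and our queries contain decryption keys. Keys are indexed by vectors $a\in\F_2^r$, and each record has a public label $w\in\F_2^r$. We use two kinds of records. A \emph{plain} record holds a bit $y$, and every key decrypts it to $y$. A \emph{probe} holds a bit $\sigma$, and key $a$ decrypts it to $\sigma+\ip wa$. The holder of one key cannot distinguish a probe from a plain record with the same decrypted value. Security against one key is all we need, because the curator is given no key and each evaluation of the summary is given only one.

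Suppose that all records are plain and hold the same bit. An accurate summary then reveals this bit to every key. Change the records from $0$ to $1$, one at a time. At some position, the expected output of the evaluator moves by $\Omega(1/n)$. Now place a probe at that position. Each key sees the probe as a plain record, so the evaluator's output, as a function of $a$, has correlation $\Omega(1/n)$ with $\sigma+\ip wa$. If the probe is deleted, however, the summary is essentially independent of $w$, and Parseval's identity bounds the typical correlation by $O(2^{-r/2})$. For $2^r\gg n^2$, this gap violates privacy.

The labels already take $\Theta(n^2)$ values, so encryption may add only a constant number of bits to a record. For each label we take pseudorandom bits $(z_b)_{b\in\F_2^r}$ and let key $a$ compute all of them except $z_a$. A record is masked with the two bits $\sum_bz_b\ip wb$ and $\sum_bz_b$. The combination $\sum_bz_b\ip w{a+b}$ of these masks does not involve $z_a$, so key $a$ can decrypt. The missing bit $z_a$ hides everything else. This identity comes from Roy's protocol for oblivious transfer extension~\cite{Roy22}. Splitting the label into $t$ pieces reduces the decryption time from about $2^r$ to about $2^{r/t}$, at the cost of $t-1$ more bits per record.

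For maximum error, we place many such datasets side by side and decode their bits from subset sums, using the exhaustive attack of Dinur and Nissim~\cite{DN03}.

\subsection{Related Work}

Dwork et al.~\cite{DNRRV09} proved the first computational lower bounds for query release. From one-way functions, they showed that \emph{synthetic data} is hard to generate, even over a universe of polynomial size. Ullman and Vadhan~\cite{UV11} extended the hardness of synthetic data to two-way marginals over a large universe. Neither argument applies to other kinds of summaries.

For arbitrary summaries, Dwork et al.\ gave a reduction from traitor tracing, in which the universe is the set of user keys. Schemes with short keys and ciphertexts are known from iO~\cite{BZ14} and from learning with errors~\cite{GKW18}, but their keys are at least as long as the security parameter. Ullman~\cite{Ull13} showed from one-way functions that $n^{2+o(1)}$ queries supplied as input are hard to answer, again over a superpolynomial universe. The closest results to ours are the following.

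\begin{center}
\begin{tabular}{llll}
Reference & Assumption & Summary & Universe size\\\hline
\cite{DNRRV09} & one-way functions & synthetic data & $\poly(n)$\\
\cite{KMUZ16} & iO and one-way functions & arbitrary & $\tilde O(n^7)$\\
\cite{KMUW18} & one-way functions & arbitrary & superpolynomial\\
Theorem~\ref{thm:owf} & one-way functions & arbitrary & $O(n^2)$
\end{tabular}
\end{center}

The analyses in~\cite{KMUZ16,KMUW18} bound a second moment by requiring security against two queries at once. We bound it by Parseval's identity, and this is why our encryption scheme can be so small. That scheme is a restricted form of single-key functional encryption~\cite{SS10,GVW12}. Changing one user at a time is standard in tracing~\cite{BS98,BSW06}, and correlating the output with a missing record is the basis of fingerprinting lower bounds~\cite{BUV14,DSSUV15}. The idea of composing a tracing attack with a reconstruction attack, which we use in Section~\ref{sec:max}, is due to Bun, Ullman, and Vadhan~\cite{BUV14}.

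\section{Preliminaries}

Logarithms are in base two. We write $\ip\cdot\cdot$ for the inner product over $\F_2$ and identify $\F_2$ with $\{0,1\}$. Algorithms and adversaries are modeled as Boolean circuits. Accordingly, one-way functions are assumed to be secure against polynomial-size circuits.

\subsection{Differential Privacy}

Datasets $D,D'\in\cX^n$ are \emph{neighbors} if they differ in at most one record.

\begin{definition}[Differential privacy~\cite{DMNS06,DKMMN06}]\label{def:dp}
A randomized algorithm $\San$ is \emph{$(\eps,\delta)$-DP} if $\Pr[\San(D)\in A]\le e^\eps\Pr[\San(D')\in A]+\delta$ for all neighbors $D,D'$ and all sets $A$.
\end{definition}

Integrating over level sets shows that every function $\psi$ with values in $[0,1]$ then satisfies
\begin{equation}\label{eq:dp}
e^{-\eps}\,\E[\psi(\San(D'))]-\delta\ \le\ \E[\psi(\San(D))]\ \le\ e^\eps\,\E[\psi(\San(D'))]+\delta.
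\end{equation}

\subsection{Query Release}

A \emph{workload with $L$-bit descriptions} is a family $\cQ=(q_s)_{s\in\{0,1\}^L}$ of predicates $q_s:\cX\to\{0,1\}$. For $D=(x_1,\dots,x_n)$, we let $q_s(D)=\sum_iq_s(x_i)$. Errors are therefore measured on the scale from $0$ to $n$.

\begin{definition}[Release algorithm]
A \emph{release algorithm} consists of a randomized circuit $\San$, which maps $D\in\cX^n$ to a summary $S$, and a deterministic circuit $\Eval$, which maps $(S,s)$ to an integer in $\{0,\dots,n\}$.\footnote{Clipping and rounding a real answer increases its error by at most $1/2$ and by at most a factor of two. The coins of a randomized evaluator can be stored in the summary.} Its \emph{size} is the total size of the two circuits, and it is $(\eps,\delta)$-DP if $\San$ is. With probabilities taken over $S=\San(D)$, we say that it
\begin{itemize}
\item is \emph{$(E,\beta)$-accurate} if $\Pr[|\Eval(S,s)-q_s(D)|\le E]\ge1-\beta$ for every $D$ and every $s$;
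\item has \emph{maximum error $E$} if $\Pr[\max_s|\Eval(S,s)-q_s(D)|\le E]\ge2/3$ for every $D$.
\end{itemize}
\end{definition}

For comparison, the noisy histogram adds independent Laplace noise of scale $2/\eps$ to each of the $N$ counts and is $(\eps,0)$-DP~\cite{DMNS06}. By Chebyshev's inequality it is $(O(\sqrt{N/\beta}/\eps),\beta)$-accurate. By Bernstein's inequality and a union bound, it has maximum error $O(\sqrt{NL}/\eps)$ when $L\le N$.

\subsection{Punctured Keys}

A \emph{generator} is a polynomial-time function $G$ that maps $\kappa$ bits to $2\kappa$ bits. It is \emph{$(\tau,\eta)$-secure} at length $\kappa$ if no circuit of size $\tau$ distinguishes its output on a uniform seed from a uniform string with advantage more than $\eta$.

\begin{theorem}[\cite{HILL99}]\label{thm:hill}
If one-way functions exist, there is a generator that, for every polynomial $p$, is $(p(\kappa),1/p(\kappa))$-secure at all sufficiently large lengths $\kappa$.
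\end{theorem}

We use the tree construction of~\cite{GGM86}. Label the root of a binary tree with a seed $k\in\{0,1\}^\kappa$, and label the two children of each node with the two halves of $G$ applied to its label. For $b\in\{0,1\}^\ell$ and $x\in\{0,1\}^\nu$, let $F_k(b,x)$ be the first bit of the label at the node $b\|x$.

For $a\in\{0,1\}^\ell$, the \emph{punctured key} $k\{a\}\in\{0,1\}^{\ell\kappa}$ lists the labels of the $\ell$ siblings of the non-root nodes on the path to $a$. Given $a$ and $k\{a\}$, one can compute $F_k(b,x)$ for any $b\ne a$ with at most $\ell+\nu$ calls to $G$. The same procedure can be run on any string of length $\ell\kappa$.

\begin{fact}[\cite{GGM86,BW13,KPTZ13,BGI14}]\label{fact:ggm}
Let $G$ be $(\tau,\eta)$-secure at length $\kappa$, fix $a\in\{0,1\}^\ell$, and let $k$ be uniform. No circuit of size $\tau-\poly(\ell,2^\nu,\kappa)$ distinguishes $\big(k\{a\},(F_k(a,x))_{x\in\{0,1\}^\nu}\big)$ from a uniform string with advantage more than $(\ell+2^\nu)\eta$.
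\end{fact}

Appendix~\ref{app:ggm} recalls the short proof.

\section{Hardness from One-Way Functions}\label{sec:owf}

This section proves our main result.

\begin{theorem}\label{thm:owf}
Assume that one-way functions exist. Fix constants $\eps>0$, $\gamma\in(0,1)$, and $\alpha,\beta\in(0,1/2)$. There are a constant $C$ and explicit workloads $\cQ_n$ such that, for every polynomial $p$ and all sufficiently large $n$:
\begin{enumerate}
\item the universe of $\cQ_n$ has at most $Cn^2$ elements, and each query has a description of at most $n^\gamma$ bits and can be evaluated in time $n^\gamma$;
\item no release algorithm for $\cQ_n$ of size $p(n)$ is both $(\eps,\frac1{Cn})$-DP and $(\alpha n,\beta)$-accurate.
\end{enumerate}
\end{theorem}

We derive this from Theorem~\ref{thm:decode} below, which says that a private summary cannot convey a bit shared by a whole block of records. Theorem~\ref{thm:owf} needs only one block. We allow $B$ blocks for use in Section~\ref{sec:max}.

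\paragraph{The workload.} Fix a generator $G$ and positive integers $t,\ell,B,\kappa$. Let $r=t\ell$, and write each $w\in\F_2^r$ as $(w_1,\dots,w_t)$ with $w_j\in\F_2^\ell$. A \emph{label} is a pair $x=(h,w)\in[B]\times\F_2^r$, written with $\nu=r+\lceil\log B\rceil$ bits. We call $h$ its \emph{block}. The universe is
\[
\cX=\{\bot\}\cup\big([B]\times\F_2^r\times\F_2^{t+1}\big),\qquad|\cX|=B2^{r+t+1}+1.
\]
Let $e_0,\dots,e_t$ be the standard basis of $\F_2^{t+1}$. For a label $x=(h,w)$ and for $j\in[t]$, $b\in\F_2^\ell$, $a\in\F_2^r$, define
\[
u_{j,b}(x)=\ip{w_j}{b}\,e_0+e_j,\qquad v_a(x)=e_0+\sum_{j\in[t]}\ip{w_j}{a_j}\,e_j.
\]
These vectors satisfy
\begin{equation}\label{eq:orth}
\ip{v_a(x)}{u_{j,a_j}(x)}=\ip{w_j}{a_j}+\ip{w_j}{a_j}=0\qquad\text{for all }j\in[t].
\end{equation}

A query is described by a vector $a\in\F_2^r$, strings $K=(K_1,\dots,K_t)$ of $\ell\kappa$ bits each, and a set $J\subseteq[B]$. This takes $r+r\kappa+B$ bits. Reading $K_j$ as a key punctured at $a_j$ yields a bit $z_{j,b}(x)$ for every $b\neq a_j$ and every label $x$. The query $q_{a,K,J}$ is zero on $\bot$ and on records whose block is outside $J$. On any other record $(x,c)$, its value is
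\[
q_{a,K,J}(x,c)=\Big\langle v_a(x),\ c+\sum_{j\in[t]}\sum_{b\ne a_j}z_{j,b}(x)\,u_{j,b}(x)\Big\rangle.
\]
It can be evaluated in time $t2^\ell\poly(\kappa,r,B)$. The workload consists of all these queries, so it depends on no secret.

\paragraph{The records.} For seeds $k=(k_1,\dots,k_t)$, a label $x$, and $\mu\in\F_2^{t+1}$, let
\[
\Enc_k(x,\mu)=\Big(x,\ \mu+\sum_{j\in[t]}\sum_{b\in\F_2^\ell}F_{k_j}(b,x)\,u_{j,b}(x)\Big),\qquad K(a)=(k_1\{a_1\},\dots,k_t\{a_t\}).
\]
We call $\mu$ the \emph{content} of the record. We use two kinds of content:
\[
\plain(y)=y\,e_0,\qquad\probe(\sigma)=\sigma e_0+e_1+\dots+e_t\qquad(y,\sigma\in\F_2).
\]

\begin{observation}\label{obs:correct}
If the block of $x$ lies in $J$, then $q_{a,K(a),J}(\Enc_k(x,\mu))=\ip{v_a(x)}{\mu}$. In particular, the value is $y$ when $\mu=\plain(y)$.
\end{observation}

\begin{proof}
The terms with $b\ne a_j$ appear twice and cancel. The terms with $b=a_j$ vanish by~\eqref{eq:orth}.
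\end{proof}

\paragraph{The decoding experiment.} Let $m$ be a positive integer with $m\le2^{r-1}$ and $Bm\le n$. Let $\San$ be a randomized circuit on $\cX^n$, and let $\Dec$ be a deterministic circuit with $B$ output bits.
\begin{itemize}
\item Draw uniform seeds $k_1,\dots,k_t$ and a uniform message $y\in\{0,1\}^B$.
\item Independently for each $h\in[B]$, draw a uniform sequence of distinct vectors $w^{h,1},\dots,w^{h,m}\in\F_2^r$.
\item Let $D$ consist of the records $\Enc_k((h,w^{h,i}),\plain(y_h))$ for $h\in[B]$ and $i\in[m]$, followed by $n-Bm$ copies of $\bot$. Compute $S=\San(D)$.
\item Draw a uniform $a\in\F_2^r$ and output $\hat y=\Dec(S,a,K(a))$.
\end{itemize}
By Observation~\ref{obs:correct}, for all $a$ and $J$ we have
\begin{equation}\label{eq:value}
q_{a,K(a),J}(D)=m\sum_{h\in J}y_h,
\end{equation}
where the sum is over the integers.

\begin{theorem}\label{thm:decode}
Suppose that $G$ is $(\tau,\eta)$-secure at length $\kappa$ and that $\San$ is $(\eps,\delta)$-DP. Suppose also that the total size of $\San$ and $\Dec$ is at most $\tau-\poly(n,|\cX|,\kappa)$, for a polynomial that depends only on $G$. Then, for every $h\in[B]$,
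\[
\Pr[\hat y_h=y_h]\le\frac12+m\Big(\frac{\sinh\eps}{2^{r/2}}+\delta+2|\cX|\eta\Big).
\]
\end{theorem}

\begin{proof}
Fix $h$, and let $g=2\hat y_h-1\in\{\pm1\}$. We consider variants of the experiment that differ only in the contents of block $h$.

For $0\le i\le m$, let $H_i$ be the variant in which the first $i$ records of this block have content $\plain(1)$ and the others have content $\plain(0)$. Write $f_i=\E_{H_i}[g]$. The original experiment is $H_m$ conditioned on $y_h=1$, and $H_0$ conditioned on $y_h=0$. Hence
\begin{equation}\label{eq:ends}
\Pr[\hat y_h=y_h]=\frac12+\frac{f_m-f_0}{4}.
\end{equation}

For $i\in[m]$, let $P_i$ be the same as $H_i$, except that record $i$ of block $h$ has content $\probe(\sigma)$ for a fresh uniform bit $\sigma$. Denote the label of this record by $x^*=(h,w)$, and define
\[
y^*=\sigma+\ip wa\in\F_2,\qquad Z=(-1)^{1+y^*}g.
\]
We bound $\E_{P_i}[Z]$ from both sides. The lower bound uses only the security of $G$.

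\begin{claim}\label{claim:hide}
$\E_{P_i}[Z]\ge\frac12(f_i-f_{i-1})-4|\cX|\eta$.
\end{claim}

\begin{proof}
Let $P_i'$ be obtained from $P_i$ by drawing $a$ at the start and giving the record at $x^*$ the content $\plain(y^*)$. Because $\sigma$ is uniform, $y^*$ is uniform and independent of $a$, the seeds, the labels, and the message. Conditioned on $y^*=1$, the experiment $P_i'$ is $H_i$. Conditioned on $y^*=0$, it is $H_{i-1}$. Therefore
\begin{equation}\label{eq:half}
\E_{P_i'}[Z]=\tfrac12(f_i-f_{i-1}).
\end{equation}

Once $a$ is fixed, both $P_i$ and $P_i'$ depend on the seeds only through the $t$ independent strings
\[
R_j=\big(k_j\{a_j\},\ (F_{k_j}(a_j,x))_{x\in\{0,1\}^\nu}\big),\qquad j\in[t].
\]
Indeed, the first part of $R_j$ determines $F_{k_j}(b,\cdot)$ for all $b\ne a_j$. Define the \emph{ideal} version of each experiment by replacing $R_1,\dots,R_t$ with independent uniform strings.

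Fix all randomness other than these strings. Then $Z$ is computed from them by a circuit that builds the dataset and runs $\San$ and $\Dec$ once each. Apply Fact~\ref{fact:ggm} to one string at a time, and average over the fixed randomness. In either experiment, passing to the ideal version changes $\Pr[Z=1]$ by at most
\[
t(\ell+2^\nu)\eta\le(r+tB2^{r+1})\eta\le|\cX|\eta.
\]
It thus changes $\E[Z]$ by at most $2|\cX|\eta$.

It remains to compare the ideal versions. Let $\zeta_j$ be the uniform bit that replaces $F_{k_j}(a_j,x^*)$, and condition on all randomness except $\zeta=(\zeta_1,\dots,\zeta_t)$. Since the labels in the dataset are distinct, $\zeta$ affects only the record at $x^*$. If that record has content $\mu$, it equals
\[
\Big(x^*,\ \mu+c^*+\sum_j\zeta_j\,u_{j,a_j}(x^*)\Big),
\]
where $c^*$ is a fixed vector that is the same in both experiments. Moreover,
\[
\plain(y^*)+\sum_ju_{j,a_j}(x^*)=\big(y^*+\ip wa\big)e_0+\sum_je_j=\probe(\sigma).
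\]
So flipping all bits of $\zeta$ turns the record used in $P_i'$ into the record used in $P_i$, and changes nothing else. The two ideal versions therefore give $Z$ the same distribution. Together with~\eqref{eq:half}, this proves the claim.
\end{proof}

The upper bound uses only privacy.

\begin{claim}\label{claim:parseval}
$\E_{P_i}[Z]\le\sqrt2\cdot2^{-r/2}\sinh\eps+2\delta$.
\end{claim}

\begin{proof}
Condition on the seeds, the message, and all labels other than $x^*$. Then $w$ is uniform over a set of $2^r-m+1\ge2^{r-1}$ vectors, and $\sigma$ is an independent uniform bit. For a summary $S$, define $\phi_S:\F_2^r\to\{\pm1\}$ and its Fourier coefficients by
\[
\phi_S(a)=2\,\Dec(S,a,K(a))_h-1,\qquad\hat\phi_S(w)=\E_a\big[\phi_S(a)(-1)^{\ip wa}\big].
\]
Let $Y_{w,\sigma}(S)=(-1)^{1+\sigma}\hat\phi_S(w)\in[-1,1]$. In $P_i$, the vector $a$ is independent of $(w,\sigma,S)$. Hence the conditional expectation of $Z$ is $\E[Y_{w,\sigma}(S)]$.

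Let $D^\circ$ be the dataset with the probe replaced by $\bot$, and let $S^\circ=\San(D^\circ)$. Under our conditioning $D^\circ$ is fixed, so $S^\circ$ is independent of $(w,\sigma)$. For each fixed $(w,\sigma)$, the actual dataset is a neighbor of $D^\circ$. Applying~\eqref{eq:dp} to the positive and negative parts of $Y_{w,\sigma}$ gives
\[
\E[Y_{w,\sigma}(S)]\le e^\eps\,\E[Y^+_{w,\sigma}(S^\circ)]-e^{-\eps}\,\E[Y^-_{w,\sigma}(S^\circ)]+2\delta.
\]
Averaged over $\sigma$, both $Y^+_{w,\sigma}(S^\circ)$ and $Y^-_{w,\sigma}(S^\circ)$ equal $\frac12|\hat\phi_{S^\circ}(w)|$. The conditional expectation of $Z$ is therefore at most $\sinh(\eps)\,\E|\hat\phi_{S^\circ}(w)|+2\delta$. Finally, for each fixed $S^\circ$, the Cauchy--Schwarz inequality and Parseval's identity give
\[
\E_w|\hat\phi_{S^\circ}(w)|\le\Big(2^{1-r}\sum_{w'\in\F_2^r}\hat\phi_{S^\circ}(w')^2\Big)^{1/2}=2^{(1-r)/2}.\qedhere
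\]
\end{proof}

Putting the two claims together,
\begin{align*}
\Pr[\hat y_h=y_h]-\frac12&=\frac14\sum_{i\in[m]}(f_i-f_{i-1})&&\text{by~\eqref{eq:ends}}\\
&\le\frac12\sum_{i\in[m]}\big(\E_{P_i}[Z]+4|\cX|\eta\big)&&\text{by Claim~\ref{claim:hide}}\\
&\le m\big(2^{-r/2}\sinh\eps+\delta+2|\cX|\eta\big)&&\text{by Claim~\ref{claim:parseval}.}\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:owf}]
Take $G$ from Theorem~\ref{thm:hill}. Let $\rho=\frac12-\beta$, $B=1$, $m=n$, and $t=\lceil8/\gamma\rceil$. Let $\ell$ be the least positive integer with
\[
2^{t\ell}\ge M:=\big(4n\max\{1,\sinh\eps\}/\rho\big)^2.
\]
Then $2n\le2^r\le2^tM$. Hence $|\cX|\le2^{2t+1}M+1\le Cn^2$ for a suitable constant $C$, which we take to be at least $4/\rho$.

We also have $2^\ell=O(n^{2/t})=O(n^{\gamma/4})$. Set $\kappa=\lceil n^{\gamma'}\rceil$. If the constant $\gamma'>0$ is small enough, then the description length $r+r\kappa+1$ and the evaluation time $t2^\ell\poly(\kappa,r)$ are both at most $n^\gamma$ for large $n$. This gives the first item.

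Suppose that a release algorithm $(\San,\Eval)$ of size $p(n)$ is $(\eps,\frac1{Cn})$-DP and $(\alpha n,\beta)$-accurate. Let $\Dec(S,a,K)$ output $1$ if $\Eval(S,(a,K,\{1\}))>n/2$, and $0$ otherwise. By~\eqref{eq:value}, the true answer is $ny_1$. Since $\alpha<1/2$, accuracy implies
\[
\Pr[\hat y_1=y_1]\ge1-\beta=\tfrac12+\rho.
\]

Every polynomial in $n$ is bounded by a polynomial in $\kappa$. For large $n$, Theorem~\ref{thm:decode} therefore applies with $\eta=n^{-4}$, and it gives
\[
\Pr[\hat y_1=y_1]\le\frac12+\frac\rho4+\frac1C+\frac{2C}{n}<\frac12+\rho.
\]
This is a contradiction.
\end{proof}

\section{Hardness for Maximum Error}\label{sec:max}

When all $2^L$ answers must be accurate simultaneously, the error of the noisy histogram grows by a factor of $\sqrt L$. This factor can be polynomial in $N$. We show that, under a stronger assumption, it is essentially unavoidable.

\begin{theorem}\label{thm:max}
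Suppose that, for a constant $c\in(0,1]$, some generator is $(2^{c\kappa},2^{-c\kappa})$-secure at all sufficiently large lengths $\kappa$. Then there are constants $c',C>0$ for which the following holds. Let $N$ be sufficiently large, and let $n\le N$ and $C\log^2N\le L\le N$. There is an explicit workload with $L$-bit descriptions over a universe of size $N$, with queries computable in time $\poly(N)$, such that for every $\eps\in(0,1]$, every $(\eps,\frac1{100n})$-DP release algorithm of size at most $2^{c'L/\log N}$ and maximum error $E$ satisfies
\[
E\ge c'\min\Big\{n,\ \frac1\eps\sqrt{\frac{NL}{\log N}}\Big\}.
\]
\end{theorem}

We split the universe into $B\approx L/\log N$ blocks and put about $\sqrt{N/B}/\eps$ records in each. The same key serves all blocks, so a query needs only one extra bit per block. The decoder examines all $2^B$ sets of blocks, which is why we need exponential security.

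\begin{proof}
Use the workload of Section~\ref{sec:owf} with
\[
t=1,\qquad\kappa=\Big\lfloor\frac{L}{4\log N}\Big\rfloor,\qquad B=\min\{n,\lfloor c\kappa/4\rfloor\},
\]
and with $r=\ell$ the largest integer such that $B2^{r+2}+1\le N$. Enlarge the universe to size $N$ by adding elements on which every query is zero. We have
\begin{equation}\label{eq:params}
\kappa\ge\frac{L}{8\log N}\ge\frac C8\log N,\qquad2^r\ge\frac N{8B}\ge2\log N.
\end{equation}
Since $r\le\log N$, the description length is $r+r\kappa+B\le L$, and we pad it to $L$ bits.

Consider the decoding experiment with
\[
m=\Big\lceil\frac1{100}\min\Big\{\frac nB,\ \frac{2^{r/2}}\eps\Big\}\Big\rceil.
\]
This choice is allowed. Indeed, $Bm\le n$ because $n/B\ge1$, and $m\le2^{r-1}$ because $n/B\le N/B\le8\cdot2^r$.

Let $(\San,\Eval)$ be a release algorithm as in the statement. Define $\Dec(S,a,K)$ to output the lexicographically first $\hat y\in\{0,1\}^B$ that minimizes
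\[
\max_{J\subseteq[B]}\Big|\Eval(S,(a,K,J))-m\sum_{h\in J}\hat y_h\Big|.
\]
We first show that privacy prevents this decoder from doing well.

\begin{claim}\label{claim:private}
If $c'\le c/32$ and $C$ is large enough, then $\Pr[\hat y_h=y_h]\le0.54$ for every $h\in[B]$.
\end{claim}

\begin{proof}
By~\eqref{eq:params}, the release algorithm has size at most $2^{c\kappa/4}$. The decoder calls $\Eval$ $2^B$ times and uses $4^B\poly(N)$ further gates. Including the overhead in Theorem~\ref{thm:decode}, the total size is at most $2^{c\kappa/2}\poly(N)$. This is at most $2^{c\kappa}$ for large $C$, because $2^{c\kappa}\ge N^{cC/8}$. Theorem~\ref{thm:decode} thus applies with $\eta=2^{-c\kappa}$.

Since $\sinh\eps\le1.2\eps$ for $\eps\le1$, and $2^r\ge2\log N$, for large $N$ and $C$ we have
\[
\frac{m\sinh\eps}{2^{r/2}}\le0.012+\frac{1.2}{2^{r/2}}\le0.02,\qquad\frac m{100n}\le0.01,\qquad2mN\eta\le2N^2\,2^{-c\kappa}\le0.01.
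\]
Adding these bounds to $1/2$ proves the claim.
\end{proof}

On the other hand, an accurate summary lets the decoder recover most of the message.

\begin{claim}\label{claim:accurate}
If every answer computed from $S$ has error at most $E$, then $\hat y$ and $y$ differ in at most $4E/m$ positions.
\end{claim}

\begin{proof}
By~\eqref{eq:value}, the decoder's objective is at most $E$ at $y$, and hence also at $\hat y$. The triangle inequality gives $m\,|\sum_{h\in J}(y_h-\hat y_h)|\le2E$ for every $J$. Apply this to $J=\{h:y_h>\hat y_h\}$ and to $J=\{h:y_h<\hat y_h\}$, and add the two bounds.
\end{proof}

Suppose that $E\le Bm/40$. By Claim~\ref{claim:accurate}, with probability at least $2/3$, at least $90\%$ of the bits of $\hat y$ are correct. The expected fraction of correct bits is then at least $0.6$, contradicting Claim~\ref{claim:private}. We conclude that
\[
E>\frac{Bm}{40}\ge\frac1{4000}\min\Big\{n,\ \frac{B2^{r/2}}\eps\Big\}.
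\]
If $B=n$, the minimum equals $n$. Otherwise $B\ge c\kappa/8\ge cL/(64\log N)$, and~\eqref{eq:params} gives
\[
B2^{r/2}\ge\sqrt{NB/8}\ge\sqrt{\frac{cNL}{512\log N}}.
\]
In both cases the theorem follows for a sufficiently small $c'$.
\end{proof}

\section{Conclusion and Open Questions}

We have shown that one-way functions make non-interactive private query release hard once the universe exceeds a constant multiple of $n^2$, which is exactly where the noisy histogram stops working. This removes obfuscation from the small-universe theorem of~\cite{KMUZ16} and lowers its exponent from $7$ to the optimal value $2$.

Several questions remain. The other theorem of~\cite{KMUZ16} concerns a fixed workload of polynomial size over a large universe, and it also assumes iO. Our argument does not extend to that setting, because the curator could then examine every query, whereas Claim~\ref{claim:hide} relies on only one key being visible. Can obfuscation be avoided there as well?

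The factor of $\sqrt{\log N}$ lost in Theorem~\ref{thm:max} comes from the length of a punctured key, and it would be good to remove it. Finally, we do not know whether one-way functions are necessary for hardness over small universes.

\begin{thebibliography}{DKMMN06}\small

\bibitem[BGI14]{BGI14} E.~Boyle, S.~Goldwasser, and I.~Ivan. Functional signatures and pseudorandom functions. In \emph{PKC}, 2014.

\bibitem[BLR08]{BLR08} A.~Blum, K.~Ligett, and A.~Roth. A learning theory approach to non-interactive database privacy. In \emph{STOC}, 2008.

\bibitem[BS98]{BS98} D.~Boneh and J.~Shaw. Collusion-secure fingerprinting for digital data. \emph{IEEE Trans. Inf. Theory}, 44(5), 1998.

\bibitem[BSW06]{BSW06} D.~Boneh, A.~Sahai, and B.~Waters. Fully collusion resistant traitor tracing with short ciphertexts and private keys. In \emph{EUROCRYPT}, 2006.

\bibitem[BUV14]{BUV14} M.~Bun, J.~Ullman, and S.~Vadhan. Fingerprinting codes and the price of approximate differential privacy. In \emph{STOC}, 2014.

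\bibitem[BW13]{BW13} D.~Boneh and B.~Waters. Constrained pseudorandom functions and their applications. In \emph{ASIACRYPT}, 2013.

\bibitem[BZ14]{BZ14} D.~Boneh and M.~Zhandry. Multiparty key exchange, efficient traitor tracing, and more from indistinguishability obfuscation. In \emph{CRYPTO}, 2014.

\bibitem[DKMMN06]{DKMMN06} C.~Dwork, K.~Kenthapadi, F.~McSherry, I.~Mironov, and M.~Naor. Our data, ourselves: Privacy via distributed noise generation. In \emph{EUROCRYPT}, 2006.

\bibitem[DMNS06]{DMNS06} C.~Dwork, F.~McSherry, K.~Nissim, and A.~Smith. Calibrating noise to sensitivity in private data analysis. In \emph{TCC}, 2006.

\bibitem[DN03]{DN03} I.~Dinur and K.~Nissim. Revealing information while preserving privacy. In \emph{PODS}, 2003.

\bibitem[DNRRV09]{DNRRV09} C.~Dwork, M.~Naor, O.~Reingold, G.~Rothblum, and S.~Vadhan. On the complexity of differentially private data release: Efficient algorithms and hardness results. In \emph{STOC}, 2009.

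\bibitem[DSSUV15]{DSSUV15} C.~Dwork, A.~Smith, T.~Steinke, J.~Ullman, and S.~Vadhan. Robust traceability from trace amounts. In \emph{FOCS}, 2015.

\bibitem[Fit26]{Fit26} J.~Fitzsimons. Pure-DP statistical query release at the conjectured square-root rate. arXiv:2607.20418, 2026.

\bibitem[GGM86]{GGM86} O.~Goldreich, S.~Goldwasser, and S.~Micali. How to construct random functions. \emph{J. ACM}, 33(4), 1986.

\bibitem[GKW18]{GKW18} R.~Goyal, V.~Koppula, and B.~Waters. Collusion resistant traitor tracing from learning with errors. In \emph{STOC}, 2018.

\bibitem[GRU12]{GRU12} A.~Gupta, A.~Roth, and J.~Ullman. Iterative constructions and private data release. In \emph{TCC}, 2012.

\bibitem[GVW12]{GVW12} S.~Gorbunov, V.~Vaikuntanathan, and H.~Wee. Functional encryption with bounded collusions via multi-party computation. In \emph{CRYPTO}, 2012.

\bibitem[HILL99]{HILL99} J.~H{\aa}stad, R.~Impagliazzo, L.~Levin, and M.~Luby. A pseudorandom generator from any one-way function. \emph{SIAM J. Comput.}, 28(4), 1999.

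\bibitem[HR10]{HR10} M.~Hardt and G.~Rothblum. A multiplicative weights mechanism for privacy-preserving data analysis. In \emph{FOCS}, 2010.

\bibitem[KMUW18]{KMUW18} L.~Kowalczyk, T.~Malkin, J.~Ullman, and D.~Wichs. Hardness of non-interactive differential privacy from one-way functions. In \emph{CRYPTO}, 2018.

\bibitem[KMUZ16]{KMUZ16} L.~Kowalczyk, T.~Malkin, J.~Ullman, and M.~Zhandry. Strong hardness of privacy from weak traitor tracing. In \emph{TCC}, 2016.

\bibitem[KPTZ13]{KPTZ13} A.~Kiayias, S.~Papadopoulos, N.~Triandopoulos, and T.~Zacharias. Delegatable pseudorandom functions and applications. In \emph{CCS}, 2013.

\bibitem[Roy22]{Roy22} L.~Roy. SoftSpokenOT: Quieter OT extension from small-field silent VOLE in the Minicrypt model. In \emph{CRYPTO}, 2022.

\bibitem[SS10]{SS10} A.~Sahai and H.~Seyalioglu. Worry-free encryption: Functional encryption with public keys. In \emph{CCS}, 2010.

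\bibitem[Ull13]{Ull13} J.~Ullman. Answering $n^{2+o(1)}$ counting queries with differential privacy is hard. In \emph{STOC}, 2013.

\bibitem[UV11]{UV11} J.~Ullman and S.~Vadhan. PCPs and the hardness of generating private synthetic data. In \emph{TCC}, 2011.

\bibitem[Vad17]{Vad17} S.~Vadhan. The complexity of differential privacy. In \emph{Tutorials on the Foundations of Cryptography}. Springer, 2017.

\bibitem[Zou26]{Zou26} Z.~Zou. Pure differentially private query release via Laplace input smoothing. arXiv:2611.04721, 2026.

\end{thebibliography}

\appendix

\section{Security of Punctured Keys}\label{app:ggm}

We recall the standard hybrid argument behind Fact~\ref{fact:ggm}. The string $\big(k\{a\},(F_k(a,x))_x\big)$ is computed by applying $G$ at $\ell+2^\nu-1$ nodes. These are the $\ell$ proper ancestors of $a$ and the $2^\nu-1$ internal nodes of the subtree of depth $\nu$ rooted at $a$. None of their labels appears in the string.

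Order these nodes by depth. In the $i$th hybrid, give the children of the first $i$ nodes independent uniform labels, and apply $G$ as usual at the remaining nodes. Hybrid $0$ is the real string. The last hybrid is uniform, since the string consists of labels of distinct nodes, or of their first bits.

In hybrid $i-1$, the label of the $i$th node is uniform and is used only as an input to $G$. A distinguisher between hybrids $i-1$ and $i$ therefore gives a distinguisher for $G$ with the same advantage and $\poly(\ell,2^\nu,\kappa)$ additional gates. Summing over the hybrids bounds the total advantage by $(\ell+2^\nu)\eta$.

\end{document}
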